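\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\ee}{\mathfrak e}

\begin{document}
\title[Scalar curvature and Euclidean volume growth]{Scalar curvature and harmonic functions on three-manifolds with Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

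\begin{abstract}
For a complete $3$-manifold with nonnegative Ricci curvature and asymptotic volume ratio $V>0$, we prove that
$$\limsup_{r\to\infty}\frac1r\int_{B_r}R\le 4\pi\Big(\frac1V-V\Big),$$
and that the constant is optimal for every $V$. This determines the sharp constant in Yau's problem on the integral of scalar curvature for three-manifolds with Euclidean volume growth. The level sets of a harmonic function $u$ control the weighted curvature $R|\nabla u|$, and we compute exactly how much can be lost in removing the weight.
\end{abstract}

\maketitle

\section{Introduction}

Finding higher-dimensional counterparts of the Cohn-Vossen inequality is an old problem in Riemannian geometry. Yau \cite[Problem 9]{Yau} asked whether $r^{2-n}\int_{B_r}R$ remains bounded on a complete $n$-manifold with $\Ric\ge0$, where $R$ is the scalar curvature. Petrunin \cite{Pet} proved this under nonnegative sectional curvature. Under the Ricci bound alone it fails in dimension three, by examples of Hao--Zhu \cite{HZ} and Xu \cite{X3} in which the volume collapses. Naber \cite[Conjecture 2.18]{Nab} conjectured that a bound holds in the absence of collapse, and Jiang--Liu \cite{JL} proved this for K\"ahler manifolds.

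In dimension three, Stern \cite{St} and Bray--Stern \cite{BS} studied scalar curvature through a harmonic function $u$. Their idea is to rewrite the Ricci term in the Bochner formula by means of the Gauss equation, and then to apply Gauss--Bonnet on the level sets of $u$, with a geodesic curvature term when these have boundary. What this controls is $\int R|\nabla u|$. Weighted estimates of this kind for the Green's function appear in \cite{X1,MW1,CXZ}. Unweighted results have needed further hypotheses. Writing
$$V=\lim_{r\to\infty}\frac{\vol B_r}{\omega_3r^3}$$
for the asymptotic volume ratio, Xu \cite{X2} showed that $r^{-1}\int_{B_r}R\to8\pi(1-V)$ on manifolds with a pole, and Hu \cite{Hu} treated nonnegative sectional curvature. Munteanu--Wang \cite{MW2} obtained the upper bound $8\pi$ when $R$ lies between positive constants, and conjectured it in general.

In the present paper we find the optimal unweighted bound in terms of $V$. It is neither $8\pi(1-V)$ nor $8\pi$. The reason is that the weight can degenerate by a definite factor along lines of cone points at infinity. Let $C_\beta$ be the flat two-dimensional cone of angle $2\pi\beta$, and call $\RR\times\{\text{vertex}\}$ the \emph{axis} of $\RR\times C_\beta$. Our basic estimate is the following.

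\begin{theorem}\label{line.thm}
Let $(M_j,p_j)$ be complete $3$-manifolds with $\Ric\ge0$ and asymptotic volume ratios bounded away from zero, converging to $\RR\times C_\beta$. Then the measures $R\,d\!\vol$ are locally bounded, and each weak limit is carried by the axis, with a density $f$ satisfying
$$4\pi(1-\beta)\le f\le2\pi\Big(\frac1\beta-\beta\Big).$$
\end{theorem}

Applying this to the tangent cones at infinity of a single manifold gives our main result.

\begin{theorem}\label{main.thm}
Let $M$ be a complete $3$-manifold with $\Ric\ge0$ and asymptotic volume ratio $V>0$. Then
$$8\pi(1-V)\le\liminf_{r\to\infty}\frac1r\int_{B_r}R\le\limsup_{r\to\infty}\frac1r\int_{B_r}R\le4\pi\Big(\frac1V-V\Big).$$
\end{theorem}

\begin{remark}
The content of the theorem is the upper bound. The lower bound, which is attained by rotationally symmetric metrics, follows from the weighted identity alone; compare \cite{CXZ,CLL}.
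\end{remark}

Examples show that the upper bound cannot be lowered.

\begin{theorem}\label{sharp.thm}
For every $V\in(0,1)$ and $\epsilon>0$, there is a complete metric on $\RR^3$ with $\Ric\ge0$, asymptotic volume ratio $V$, and
$$\limsup_{r\to\infty}\frac1r\int_{B_r}R\ge4\pi\Big(\frac1V-V\Big)-\epsilon.$$
\end{theorem}

Together, the two theorems locate the exact range of the conjecture in \cite{MW2} among manifolds with Euclidean volume growth.

\begin{corollary}
Let $V\in(0,1]$. The bound $\limsup r^{-1}\int_{B_r}R\le8\pi$ holds for all complete $3$-manifolds with $\Ric\ge0$ and asymptotic volume ratio $V$ if and only if $V\ge\sqrt2-1$.
\end{corollary}

The constant has a simple explanation. Take $u$ to approximate the coordinate along the axis, and move towards the axis through smaller and smaller scales. The cone angle $2\pi w$ seen at each scale opens from $2\pi\beta$ to $2\pi$, and Gauss--Bonnet says that an increase $dw$ releases weighted curvature $4\pi\,dw$. We show that on average $|\nabla u|$ falls no faster than $\beta/w$. This suggests the bound $4\pi\int_\beta^1(w/\beta)\,dw=2\pi(\beta^{-1}-\beta)$.

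After some preliminaries, Section \ref{id.sec} derives two versions of the level set identity. Section \ref{reg.sec} shows that removing the weight costs almost nothing on almost Euclidean balls. Section \ref{line.sec} treats lines, Section \ref{main.sec} proves Theorems \ref{line.thm} and \ref{main.thm}, and Section \ref{ex.sec} gives the examples. The idea of controlling the degeneration of a harmonic function by the entropy drop at pairs of points is due to Cheeger--Jiang--Naber \cite{CJN}. We need it with the exact constant, and also uniformly as the cone angle tends to $2\pi$. A core that is longer than the tube around it, as in our examples, already appears in \cite{HZ}.

\section{Harmonic functions and entropy on noncollapsed three-manifolds}

Fix $V_0>0$. Until Section \ref{ex.sec}, a \emph{manifold} is a complete $3$-manifold with $\Ric\ge0$ and asymptotic volume ratio at least $V_0$. It is diffeomorphic to $\RR^3$, by Liu's classification \cite{Liu}. We write $a\lesssim b$ for $a\le Cb$, where $C$ may depend on $V_0$. The symbol $\Psi$ denotes a quantity tending to zero with the small parameter under discussion. Functions are identified with measures, so that $f(B)=\int_Bf$ and $f(\varphi)=\int\varphi f$. We set $\mu=R\,d\!\vol$ and
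\begin{gather*}
m(f,f')=\langle\nabla^2f,\nabla^2f'\rangle+\Ric(\nabla f,\nabla f'),\qquad m_f=m(f,f),\\
n_f=R|\nabla f|+\frac{|\nabla^2f|^2}{|\nabla f|},\qquad \rho_f(B_r)=r\Big(\fint_{B_r}|\nabla^2f|^{3/2}\Big)^{2/3}.
\end{gather*}
For $u$ harmonic and $f$ arbitrary, the Bochner formula and the refined Kato inequality give
\begin{gather}
m(u,f)(\varphi)=-\int\nabla^2u(\nabla f,\nabla\varphi),\qquad \Delta|\nabla u|^2=2m_u,\label{boch}\\
m_f(B_r)\lesssim\int_{B_{2r}}(\Delta f)^2+r^{-2}|\nabla f|^2,\label{cacc}\\
\Delta|\nabla u|=\frac{m_u-|\nabla|\nabla u||^2}{|\nabla u|}\ge\frac{|\nabla^2u|^2}{3|\nabla u|}.\label{kato}
\end{gather}
The last line holds as distributions across critical points. To see this, compute $\Delta(|\nabla u|^2+\delta)^{1/2}$, and use Fatou's lemma followed by dominated convergence.

A harmonic map $U:B_r\to\RR^l$ is \emph{$\epsilon$-splitting} if $|\nabla U_i|\le1+\epsilon$ and $\fint(|\langle\nabla U_i,\nabla U_j\rangle-\delta_{ij}|+r^2m_{U_i})\le\epsilon$. It is $\epsilon$-splitting \emph{at} $(x,r)$ if this holds on $B_s(x)$ for all $r\le s\le r/\epsilon$. We use the following known facts.

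\smallskip
(F1) \cite{CC1,CC2,CC3} Pointed manifolds subconverge to limits $X$, and volumes converge. Each $x\in X$ has a density $\theta(x)=\lim_{r\to0}\vol B_r(x)/\omega_3r^3$. If this ratio is constant in $r$, then $X$ is a metric cone with vertex $x$. A limit cone splitting a line is some $\RR\times C_\beta$, and a limit splitting a plane is $\RR^3$. Bounded harmonic functions subconverge uniformly and in energy. Splitting maps to $\RR^l$ exist precisely when balls almost split off $\RR^l$, up to a change of $\epsilon$ and of the radius.

(F2) \cite{Gi,Ket,LS} If $X=\RR\times Y$, or if $X$ is the cone over $Y$, then $Y$ is an Alexandrov surface without boundary, of curvature at least $0$ or $1$ respectively. Thus, apart from the vertex, $\{\theta<1\}$ is a countable union of lines or rays, with tangent cones $\RR\times C_{\beta_i}$. If $V$ is the asymptotic volume ratio of $X$, then $\beta_i\ge V$, and Gauss--Bonnet gives $\sum(1-\beta_i)\le1-V$ in the first case and $\sum(1-\beta_i)\le2(1-V)$ in the second.

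(F3) \cite{LY,Ding} The heat kernels $H_T$ satisfy two-sided Gaussian bounds and converge locally uniformly. At the vertex of a cone with volume ratio $V$, we have $H_T=V^{-1}(4\pi T)^{-3/2}e^{-d^2/4T}$.

(F4) \cite[Theorem 1.9]{CJN} For $\epsilon>0$, the set $\{\theta\le1-\epsilon\}$ has locally finite $\mathcal H^1$ measure, and at almost all of its points every tangent cone splits a line.

(F5) \cite[Theorems 7.2 and 7.10]{CJN} Let $v$ be an $\epsilon$-splitting map to $\RR^3$ on a ball of $\epsilon$-almost Euclidean volume. Then $v$ is a diffeomorphism on an interior ball. On every smaller interior ball $B_s$, a linear transformation of $v$ is $\Psi$-splitting and is a $\Psi s$-Gromov--Hausdorff approximation.

\smallskip
Write $\sP_T$ for the heat semigroup. Suppose $u$ is $\epsilon$-splitting at $(x,r)$, and let $\varphi$ be a Cheeger--Colding cutoff for $B_{r/2\epsilon}(x)\subset B_{r/\epsilon}(x)$. By \eqref{boch} and the Gaussian bounds,
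\begin{equation}\label{heat}
\sP_T(\varphi|\nabla u|^2)=1-2\int_T^{r^2}\sP_t(\varphi m_u)\,dt+O(\Psi)\quad\text{on }B_{100r}(x),\quad 0\le T\le r^2.
\end{equation}

For a pole $y$ and a time $T$, put $F_y=-2T\log H_T(y,\cdot)$ and
$$N(y,T)=-\int H_T\log H_T-\tfrac32\log(4\pi eT),\qquad W=\partial_T(TN).$$
Ni's entropy formula \cite{Ni} states that $W(y,0)=0$ and
\begin{equation}\label{ni}
\cP(y,T):=-T\partial_TW=\frac12\int\big(|\nabla^2F_y-g|^2+\Ric(\nabla F_y,\nabla F_y)\big)H_T(y,\cdot).
\end{equation}
Hence $\theta(y,r):=e^{N(y,r^2)}$ is nonincreasing in $r$. By (F3) it is continuous under convergence, and at the vertex of a cone it equals the volume ratio. On a limit it therefore decreases from $\theta(y)$ to the asymptotic volume ratio, and it is constant only if the limit is a cone with vertex $y$. Since $N$ is an average of the monotone quantity $W$,
\begin{equation}\label{pinch}
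\int_{T_1}^{T_2}\cP(y,T)\frac{dT}T\le N(y,T_1)+N(y,T_2)-2N(y,2T_2).
\end{equation}

\begin{lemma}\label{gap.lem}
Let $B=B_r(x)$, and let $U$ be an $\epsilon$-splitting map to $\RR^l$ on $B$ and on $B_{2r}(x)$. Suppose that $l=3$, or that $l=1$ and the volume ratio of $B_{r/8}(x)$ is at most $1-c_0$. Given $f$, choose $c\in\RR^l$ so that $w=f-c\cdot U$ has gradient orthogonal to each $\nabla U_i$ in $L^2(B)$. If $\epsilon\le\epsilon(c_0)$, then $(\fint_B|\nabla w|^3)^{1/3}\le C(c_0)\rho_w(B)$.
\end{lemma}

\begin{proof}
Take $r=1$. The Sobolev--Poincar\'e inequality bounds the $L^3$ oscillation of $|\nabla w|$ by $C\rho_w$. If the lemma fails, we obtain a sequence with $\epsilon\to0$, $\rho_w\to0$ and $|\nabla w|\to1$ in $L^3$. The functions $\langle\nabla w,\nabla U_i\rangle$ have mean zero and gradients tending to zero in $L^1$, so they tend to zero in $L^1$. For $l=3$ this gives four almost orthonormal vectors at some point. For $l=1$, note that $\Delta w\to0$ in $L^{3/2}$, so $w$ is $W^{1,2}$-close to its harmonic replacement. Together with $U$, that function forms a splitting map to $\RR^2$ on $B_{1/2}(x)$, and (F1) contradicts the volume hypothesis.
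\end{proof}

\begin{lemma}\label{carl.lem}
Consider a family of balls $B_s(y)$ with dyadic radii. Suppose that for $s\le s_0$, at most $C(s_0/s)^{5/2}$ members of radius $s$ are centered in any given ball of radius $s_0$. Then, for each fixed $K$,
$$\sum s^3\Big(\fint_{B_{Ks}(y)}|f|^{3/2}\Big)^{4/3}\lesssim\int f^2,$$
the integral being over the union of the balls $B_{Ks}(y)$.
\end{lemma}

\begin{proof}
Let $f^*$ be the maximal function of $|f|^{3/2}$. By the Vitali lemma and the counting hypothesis, the members whose average exceeds $\lambda$ satisfy $\sum s^3\lesssim\vol\{f^*>\lambda\}$. Integrate against $\lambda^{1/3}d\lambda$ and apply the maximal theorem in $L^{4/3}$.
\end{proof}

\section{Derivation of the level set identities}\label{id.sec}

We start from the pointwise formula used in \cite{St,BS}. If $u$ is harmonic and $K_\Sigma$ is the Gauss curvature of its level sets, then away from critical points
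\begin{equation}\label{stern}
n_u=2\Delta|\nabla u|+2K_\Sigma|\nabla u|.
\end{equation}
We apply it first to closed level sets. The computation is a version of those in \cite{Col,MW1,CXZ}.

\begin{lemma}\label{cone.lem}
Let $(M_j,y_j)$ converge to a cone with vertex $o$ and volume ratio $V$. Let $G=1/b$ be $4\pi V$ times the minimal Green's function with pole $y_j$. Then $b\to d(o,\cdot)$, and $|\nabla b|\to1$ in $L^2$ on annuli. Moreover
$$\int_{\{b=s\}}R\longrightarrow8\pi(1-V)\quad\text{in }L^1_{loc}\big((0,\infty),ds\big),$$
and on each annulus $(|\nabla^2G|-k)_+\to0$ in $L^2$ for some constant $k$.
\end{lemma}

\begin{proof}
The convergence of $b$ and $|\nabla b|$ follows from (F3) and (F1). Put $q=|\nabla G|$, and consider the nonnegative functions
$$Z_1=\frac{|\nabla^2G|^2-\frac32|\nabla q|^2}q,\quad Z_2=\frac{\Ric(\nabla G,\nabla G)}q,\quad Z_3=\frac{|\nabla q-2q\nabla G/G|^2}q.$$
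By \eqref{kato}, $\Delta q=Z_1+Z_2+|\nabla q|^2/2q$. Integration by parts gives, for $\psi\in C_c^\infty(0,\infty)$,
$$\int\psi(G)\big(Z_1+Z_2+\tfrac12Z_3\big)=\int q^3\big(\psi''+2\psi'/G\big)\longrightarrow4\pi V\int(t^2\psi')'\,dt=0.$$
So each $Z_i$ tends to zero in $L^1$ on annuli, which proves the claim about $\nabla^2G$. Now \eqref{stern} becomes
$$2K_\Sigma q=Rq+\frac{|\nabla q|^2}{2q}-Z_1-2Z_2=Rq+\frac{2q^3}{G^2}+o_{L^1}(1).$$
Each regular level set $\Sigma_t=\{G=t\}$ has flux $\int_{\Sigma_t}q=4\pi V$, and $q/G^2\to1$. The coarea formula and Gauss--Bonnet therefore give
$$4\pi\chi(\Sigma_t)=\int_{\Sigma_t}R+8\pi V+o_{L^1(dt)}(1).$$
Since $M_j\cong\RR^3$, the maximum principle shows that $\Sigma_t$ is connected. If $\Sigma_t$ is not a sphere, then $R\ge0$ forces the error term to be at least $8\pi V+4\pi|\chi(\Sigma_t)|$ in size. Hence $\chi(\Sigma_t)\to2$ in $L^1_{loc}$.
\end{proof}

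Next we use level sets with boundary, as in \cite{BS,BKKS}. Let $v$ be a harmonic diffeomorphism, with $|\nabla v_i|\le2$, from an open set onto a ball in $\RR^3$. Put
$$h^{ij}=\langle\nabla v_i,\nabla v_j\rangle-\delta_{ij},\qquad m^{ij}=m(v_i,v_j).$$
Test functions $\zeta$ on the ball are composed with $v$, subscripts on them denote Euclidean derivatives, and $\Delta_0$ is the Euclidean Laplacian. We write $\approx$ for equality up to an error $C(\zeta)\int(|h|^2+|h||\nabla^2v|)$.

\begin{lemma}\label{chart.lem}
For each $j$ we have $\int(m^{ij}-\frac12\delta_{ij}\tr m)\zeta_i\approx0$. If $\zeta=\psi_1(z_1)\psi_2(|(z_2,z_3)|)$ with $\psi_2$ constant near zero, then $n_{v_1}(\zeta)\approx(\tr m)(\zeta)$.
\end{lemma}

\begin{proof}
Write $D_j=\langle\nabla v_j,\nabla\,\cdot\,\rangle$. Since $v$ is harmonic and its Jacobian is $1+\frac12\tr h+O(|h|^2)$, we have
\begin{gather*}
m^{ij}(\zeta)\approx\tfrac12\int h^{ij}\Delta_0\zeta,\qquad\int\zeta D_jh\approx-\int\zeta_jh,\\
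\int\zeta\approx\int_{\RR^3}\zeta\,dz-\tfrac12\int\zeta\tr h.
\end{gather*}
Applying the last relation to $\zeta_j$ and using $\int(\delta_{ij}+h^{ij})\zeta_i=0$, we get
\begin{equation}\label{gauge}
\int\big(h^{ij}-\tfrac12\delta_{ij}\tr h\big)\zeta_i\approx0.
\end{equation}
The first assertion follows on replacing $\zeta$ by $\Delta_0\zeta$.

For the second, let $u=v_1$ and $f=|(v_2,v_3)|$, and let $\tau$ be the unit tangent to the common level curves of $u$ and $f$. Apply Gauss--Bonnet to the discs $\{u=t,\ f\le s\}$, and integrate against $-\psi_1(t)\psi_2'(s)$. This gives
\begin{align*}
\int\zeta K_\Sigma|\nabla u|={}&2\pi\psi_2(0)\int_\RR\psi_1\\
&+\int\psi_1\psi_2'\Big(|\nabla u|\nabla^2f(\tau,\tau)-\frac{\langle\nabla f,\nabla u\rangle}{|\nabla u|}\nabla^2u(\tau,\tau)\Big).
\end{align*}
Let $\omega,\vartheta$ be the Euclidean radial and angular unit vectors in the $(z_2,z_3)$ plane. Then $\tau=\vartheta_j\nabla v_j+O(|h|)$, and $dv(\tau)=\lambda\vartheta$ with $\lambda^2=1+h_{\vartheta\vartheta}+O(|h|^2)$. These expansions also hold where $h$ is large, since all terms are bounded. We also have
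\begin{equation}\label{chris}
2\nabla^2v_i(\nabla v_j,\nabla v_k)=D_jh^{ik}+D_kh^{ij}-D_ih^{jk}.
\end{equation}
Up to an admissible error, the expression in parentheses is therefore
$$\frac{1+\frac12h^{11}+h_{\vartheta\vartheta}}f+\omega_i\vartheta_j\vartheta_k\big(D_jh^{ik}-\tfrac12D_ih^{jk}\big).$$
Now use the three relations at the start of the proof. The constant terms cancel, and we are left with
\begin{align*}
2\int\zeta K_\Sigma|\nabla u|&\approx\int\psi_1\Big(\psi_2''h_{\vartheta\vartheta}+\frac{\psi_2'}fh_{\omega\omega}\Big)=\int\big(\zeta_{22}h^{33}+\zeta_{33}h^{22}-2\zeta_{23}h^{23}\big)\\
&\approx\tfrac12\int(h^{22}+h^{33}-h^{11})\Delta_0\zeta.
\end{align*}
The last step uses \eqref{gauge} with $(j,\zeta)$ replaced by $(2,\zeta_2)$, $(3,\zeta_3)$ and $(1,-\zeta_1)$. Finally $2\int\zeta\Delta|\nabla u|\approx\int h^{11}\Delta_0\zeta$, and \eqref{stern} completes the proof.
\end{proof}

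\section{Scalar curvature on almost Euclidean balls}\label{reg.sec}

A ball of almost Euclidean volume may contain any number of lines with small angle defect. The next proposition shows that they do not affect the sharp constant.

\begin{proposition}\label{reg.prop}
Let $\epsilon$ be small. Suppose that $B_{1/\epsilon}(p)$ has volume ratio at least $1-\epsilon$, and that $u$ is $\epsilon$-splitting at $(p,1)$. Complete $u$ to a map $v=(u,v_2,v_3)$ that is $\Psi$-splitting at $(p,1)$. Then
\begin{equation}\label{reg1}
\mu(B_1)\lesssim n_u(B_8)\lesssim\textstyle\sum_im_{v_i}(B_{32}),
\end{equation}
and for every $k\ge0$,
\begin{equation}\label{reg2}
\int_{B_1}(1-|\nabla u|)_+\,d\mu\le\Psi\big(n_u(B_8)+k^2\big)+C\int_{B_8}(|\nabla^2u|-k)_+^2.
\end{equation}
\end{proposition}

In this section all radii are dyadic. Choose $L=L(\epsilon)\to\infty$ slowly. For $y\in B_L(p)$ and $s\le L$, let $v^{y,s}$ be a linear transformation of $v-v(y)$ whose Gram matrix has mean $I$ on $B_s(y)$. By (F5), it is $\Psi$-splitting at $(y,s)$. The transformations for comparable balls differ by almost orthogonal matrices, so those for scales $s<s'$ differ by at most $C(s'/s)^{1/4}$. Define
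\begin{gather*}
A(y,s)=\frac1s\sum_im_{v_i^{y,s}}(B_s(y)),\qquad a(y,s)=\max_{s\le s'\le L}\frac s{s'}A(y,s'),\\
P(y,s)=\int_{s^2}^{4s^2}\cP(y,T)\frac{dT}T,\qquad D_u(y,s)=\frac1sm_u(B_s(y)).
\end{gather*}
Then $a\le\Psi$, and $\sum_{s\le100}P(y,s)\le\Psi$ by \eqref{pinch}. For unit vectors $e$, Lemma \ref{chart.lem} and the Poincar\'e inequality give
\begin{equation}\label{nupper}
n_{e\cdot v^{y,s}}(B_s(y))\lesssim sA(y,4s).
\end{equation}
Call $(y,s)$ a \emph{record} if $A(y,s)=a(y,s)$, and \emph{conical} if in addition $A>0$ and $P(y,s)\le\delta_0A(y,s)$. We only consider $y\in B_{200}(p)$ and $s\le32$.

\begin{lemma}\label{conical.lem}
Given $\delta_1>0$, the following holds for $\delta_0$ and $\epsilon$ small. Let $(y,s)$ be conical, and write $v=v^{y,s}$ and $A=A(y,s)$. Then
\begin{enumerate}
\item[(i)] $(y,s/2)$ is a record;
\item[(ii)] the second eigenvalue of the matrix $s^{-1}m^{ij}(B_s(y))$ is at least $A/5$;
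\item[(iii)] $\rho_v(B_{128s}(y))^2\le\delta_1A$;
\item[(iv)] $n_{e\cdot v}(B_{2s}(y)\setminus B_{s/4}(y))\gtrsim sA$ for all unit vectors $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $s=1$, and argue along a sequence with $\delta_0,\epsilon\to0$. Fix a radius $r\ge1$ and a large $K$. On $B_{Kr}$, split $h$ into the Dirichlet potential of $\Delta h=2m$ and a harmonic part. The Green's function is in $L^2$, so the first part has $L^2$ norm at most $C(K,r)A$. By the gradient estimate, the second has oscillation on $B_r$ at most
$$CK^{-1}A(y,Kr)^{1/2}+o(A^{1/2})\lesssim(rA/K)^{1/2}.$$
Since $h$ has mean zero on $B_1$ and $K$ is arbitrary, $\int_{B_r}|h|^2=o(A)$. Thus the errors in Lemma \ref{chart.lem} are $o(A)$.

Testing $\Delta h=2m$ against truncations of $h$ shows that the integral of $|\nabla h|^2$ over $B_r\cap\{|h|\le\tau\}$ is at most $C(r)\tau A+o(A)$. By \eqref{chris} the same holds for $|\nabla^2v|^2$. The set $B_r\cap\{|h|>\tau\}$ has volume tending to zero, so H\"older's inequality gives $\rho_v(B_r)^2=o(A)$. This proves (iii).

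The measures $v_*m^{ij}/A$ subconverge to a positive semidefinite matrix of measures $\mathcal R$ on $\RR^3$. Put $\sigma=\tr\mathcal R$. By Lemma \ref{chart.lem}, $S=\frac12\sigma I-\mathcal R$ is divergence free. We claim that $\mathcal Rz=0$. Choose $T\in[1,4]$ with $\cP(y,T)=o(A)$, and apply Lemma \ref{gap.lem} on $B_{2r}$ to write
$$F_y-\tfrac12|v|^2=c\cdot v+w.$$
By (F3) the left side tends to a constant, so $c\to0$. The squares of $\rho_w$ and $\|\Delta w\|_{L^2}$ are $o(A)$, so $m_w(B_r)=o(A)$ by \eqref{cacc}. Comparing with \eqref{ni}, we obtain $\int_{B_r}m^{ij}v_iv_j=o(A)$, and the claim follows.

Testing $S$ against $\psi(|z|)z$ now gives $\int(t\psi)'(|z|)\,d\sigma=0$, whence $\sigma(B_r)=r$. This proves (i). Testing against $\psi(|z|)\langle z,e\rangle e$ with $\psi'\le0$ gives $\int\psi S(e,e)\ge0$. So the largest eigenvalue of $\mathcal R(B_1)$ is at most half its trace, which proves (ii). Finally, some ball of radius $1/100$ centered in $\{\frac12\le|z|\le1\}$ has $\sigma$-measure $\gtrsim1$. Lemma \ref{chart.lem}, applied to a small cylinder around it with axis $e$, proves (iv).
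\end{proof}

Fix a small $\eta_0$, to be chosen below, and take $\delta_1\ll\eta_0$. Call a conical pair \emph{aligned} if $m_{e\cdot v^{y,s}}(B_{64s}(y))\le\eta_0sA(y,s)$ for some unit vector $e$.

\begin{lemma}\label{scale.lem}
Let $(y,s)$ be conical, let $u$ be a linear combination of the $v_i$ with $|\nabla u|\le2$ on $B_s(y)$, and set
$$p_u(y,s)=\frac1{sA(y,s)}\int_{B_{2s}(y)}P(\cdot,s)\,n_u.$$
Then $D_u\lesssim P+p_u+\rho_u(B_{4s}(y))^2/A$ at $(y,s)$. If the pair is not aligned, then $D_u\lesssim(P+p_u)/\eta_0$.
\end{lemma}

\begin{proof}
Take $s=1$ and $v=v^{y,s}$, and write $du=\lambda\,d(e\cdot v)$ with $|e|=1$. Let $y'\in B_2(y)\setminus B_{1/4}(y)$ and $\bar P=P(y,1)+P(y',1)$. For a suitable common time, $\ell=F_y-F_{y'}$ satisfies $m_\ell(B_{128})\lesssim\bar P$. By (F3), $\ell$ is close to an affine function of $v$ with slope $d(y,y')$. Lemma \ref{gap.lem} and \eqref{cacc}, for $r=2$ or $r=64$, give a unit vector $e'$ with
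\begin{equation}\label{twopt}
m_{e'\cdot v}(B_r)\lesssim\bar P+\rho_{e'\cdot v}(B_{2r})^2.
\end{equation}
If the pair is not aligned, take $r=64$. Then (iii) yields $A\lesssim\bar P/\eta_0$, so $D_u\lesssim\lambda^2\bar P/\eta_0$.

In general, take $r=2$, and let $\sT=m^{ij}(\varphi)$ for a cutoff $\varphi$ between $B_1$ and $B_2$. Write $\rho=\rho_{e\cdot v}(B_4)$. By (ii), one choice of sign gives $A|e'\pm e|^2\lesssim\sT(e,e)+\sT(e',e')$. So \eqref{twopt} and (iii) give
$$\sT(e',e')\lesssim\bar P+\rho^2+\delta_1\sT(e,e).$$
By \eqref{boch} we have $|\sT e|\lesssim\rho$. Using (ii) again,
$$\sT(e,e)\le\lambda_1(\sT)+\frac{|\sT e|^2}{\lambda_2(\sT)}\lesssim\bar P+\frac{\rho^2}A+\delta_1\sT(e,e),$$
and the last term can be absorbed. In both cases it remains to choose $y'$. By (iv), it can be chosen so that $\lambda P(y',1)\lesssim p_u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg.prop}]
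Let $\Lambda$ be the least constant such that
\begin{equation}\label{apriori}
\mu(B_r(x))\le\Lambda\,r\,a(x,r)\quad\text{whenever }d(p,x)+100r\le200.
\end{equation}
It is finite, because $dv$ is invertible on a compact set. Fix such a pair $(x,r)$. By covering, \eqref{apriori} holds with $C\Lambda$ for all balls of radius at most $16r$ centered in $B_{9r}(x)$.

\emph{Step 1: summing over scales.} Let $u=e\cdot v^{x,r}$ with $|e|=1$. By \eqref{heat}, for $y\in B_r(x)$,
\begin{equation}\label{drop}
(1-|\nabla u|(y))_+\le\Psi+C\sum_{s\le r}D_u(y,s).
\end{equation}
Along a run of scales that are not records, $a$ halves at each step. By Lemma \ref{conical.lem}(i), such a run starts at the top or just below a record with $a\le P/\delta_0$. Hence the scales that are not conical contribute at most $\Psi$ to \eqref{drop}.

For each $s\le r$, choose a maximal $2s$-separated set $\{y_i\}$ among the $y\in B_r(x)$ with $(y,s)$ conical. Nearby records have comparable values of $A$, and $\mu(B_{2s}(y_i))\lesssim\Lambda sA(y_i,s)$. Integrating over conical pairs, we obtain
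\begin{align}
\int\sum_sp_u\,d\mu&\lesssim\Lambda\sum_s\int_{B_{8r}(x)}P(\cdot,s)\,n_u\le\Lambda\Psi n_u(B_{8r}(x)),\label{sum1}\\
\int\sum_s\frac{\rho_u^2}A\,d\mu&\lesssim\Lambda\sum_{s,i}s\rho_u(B_{6s}(y_i))^2\lesssim\Lambda\int_{B_{8r}(x)}|\nabla^2u|^2.\label{sum2}
\end{align}
The last inequality is Lemma \ref{carl.lem}. To check its hypothesis, note that a record $y_i\in B_{s_0}(z)$ has $A(y_i,s)\ge(s/4s_0)A(y_i,4s_0)$. After changing normalization, $B_s(y_i)$ carries a fraction $\gtrsim(s/s_0)^{5/2}$ of the mass of $\tr m$ on $B_{2s_0}(z)$ in the chart $v^{z,s_0}$, and these balls are disjoint. Since $\mu\le n_u+(1-|\nabla u|)_+\mu$, we conclude that
\begin{equation}\label{stepone}
\mu(B_r(x))\lesssim(1+\Lambda\Psi)\,n_u(B_{8r}(x))+\Lambda\int_{B_{8r}(x)}|\nabla^2u|^2.
\end{equation}
The same argument applies to balls of radius at most $8r$ centered in $B_r(x)$.

\emph{Step 2: the bound for $\Lambda$.} Put $w=v^{x,r}$. For $y\in B_r(x)$, let $\tau(y)$ be the largest aligned scale at most $r$, or zero if there is none. Call $y$ \emph{good} if
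$$\sum_i\sum_{\tau(y)<s\le r}D_{w_i}(y,s)\le c_1,$$
with $c_1$ a small constant. By the second part of Lemma \ref{scale.lem}, \eqref{sum1} and \eqref{nupper}, the remaining points have $\mu$-measure at most $\Lambda\Psi\eta_0^{-1}ra(x,r)$.

If $y$ is good and $\tau(y)=0$, then \eqref{heat} shows that the Gram matrix of $w$ at $y$ is at least $I/2$. So $R\le2\sum m_{w_i}$ at $y$. If $y$ is good and $\tau=\tau(y)>0$, then \eqref{heat} and (F5) show that the mean Gram matrix of $w$ on $B_\tau(y)$ is $\gtrsim I$. So $\tau A(y,\tau)\lesssim\sum m_{w_i}(B_\tau(y))$. Applying \eqref{stepone} on $B_{8\tau}(y)$ in the aligned direction, and using \eqref{nupper}, we get
$$\mu(B_{8\tau}(y))\lesssim\big(1+\Lambda(\Psi+\eta_0)\big)\sum_im_{w_i}(B_\tau(y)).$$
Summing over a Vitali subfamily gives $\Lambda\le C+C\Lambda(\eta_0+\Psi/\eta_0)$. Choosing $\eta_0$ and then $\epsilon$ small, we find $\Lambda\lesssim1$.

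\emph{Step 3: conclusion.} As $|\nabla^2u|^2\le2n_u$, \eqref{reg1} follows from \eqref{stepone} and \eqref{nupper}. For \eqref{reg2}, return to \eqref{drop} on $B_1(p)$, and let $\epsilon_1\le\Psi$ be an upper bound for $A$. The scales with $A(y,s)\le\epsilon_1^{1/2}s$ contribute $O(\epsilon_1^{1/2})$, so we may discard them. By the counting argument above, at most $C\epsilon_1^{1/2}s^{-5/2}$ points $y_i$ then remain at scale $s$, and $\sum_{s,i}s^3\le\Psi$. Now insert $|\nabla^2u|\le k+(|\nabla^2u|-k)_+$ in \eqref{sum2}, and use \eqref{reg1}.
\end{proof}

\section{Scalar curvature along a line of cone points}\label{line.sec}

We do not yet know that $\mu$ is locally bounded near a line of cone points, so we allow a normalization. A \emph{line sequence} with parameters $(\beta,\kappa)$ consists of manifolds $(M_j,p_j)\to\RR\times C_\beta$, numbers $\Lambda_j\ge1$ with $1/\Lambda_j\to\kappa$, and harmonic functions $u=u_j$ converging to the coordinate $z$ along the axis. We require that
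\begin{equation}\label{growth}
\mu(B_r)\le\Lambda_jr
\end{equation}
for all balls within a distance of $p_j$ that tends to infinity. Put
$$\nu=\Lambda_j^{-1}|\nabla u|\,\mu,\qquad\xi=\Lambda_j^{-1}(1-|\nabla u|)_+\,\mu,$$
and pass to weak limits $\nu_\infty,\xi_\infty$. Since $|\nabla u|\le1+o(1)$ by subharmonicity, $\Lambda_j^{-1}\mu\to\nu_\infty+\xi_\infty$. By \eqref{kato}, $|\nabla^2u|^2/|\nabla u|\to0$ in $L^1_{loc}$.

\begin{lemma}\label{nu.lem}
The limits are carried by the axis, and $\nu_\infty=4\pi\kappa(1-\beta)\,dz$. The density of $\xi_\infty$ is bounded, and it is $o(1-\beta)$ as $\beta\to1$, uniformly over line sequences.
\end{lemma}

\begin{proof}
Away from the axis the limit is flat, so $\mu\to0$ there by \eqref{reg1}. Apply Lemma \ref{cone.lem} with the pole converging to a point $y$ of the axis. On a ball of radius $r$ about an axis point at distance $s$ from $y$, one of the harmonic functions $G\pm s^{-2}u$ has oscillation $O(r^2)+o(1)$. So $|\nabla b|=|\nabla u|+O(r)+o(1)$ there, by the gradient estimate. It follows that the sum of $\nu_\infty$ and its reflection in $y$ is $8\pi\kappa(1-\beta)\,dz$. As $y$ is arbitrary, $\nu_\infty$ is translation invariant, which determines it. The last assertions follow from \eqref{growth} and \eqref{reg2}.
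\end{proof}

\begin{lemma}\label{conc.lem}
Let $M_j\to X$ satisfy \eqref{growth}. Let $f_j$ be harmonic over an open subset of $X$. Assume that, locally in $L^2$, $|\nabla f_j|$ converges to a positive continuous function $\gamma$, and $(|\nabla^2f_j|-k)_+\to0$ for some $k$. Then every limit of $\Lambda_j^{-1}(1-|\nabla f_j|/\gamma)_+\,\mu$ vanishes on $\{\theta=1\}$.
\end{lemma}

\begin{proof}
Cover a compact subset of $\{\theta=1\}$ by balls of a single small radius whose eightfold dilates have bounded overlap. For large $j$, Proposition \ref{reg.prop} applies on each of them to a constant multiple of $f_j$, with $\epsilon$ as small as we please. Sum \eqref{reg2}, noting that $n_{f_j}/\Lambda_j$ is locally bounded by \eqref{growth} and \eqref{kato}.
\end{proof}

\begin{proposition}\label{line.prop}
For every line sequence, $\xi_\infty\le\kappa\,\cE(\beta)\,dz$, where $\cE(\beta)=2\pi(1-\beta)^2/\beta$.
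\end{proposition}

\begin{proof}
Let $\alpha\ge0$ be the least number such that the density of $\xi_\infty$ is always at most
$$\cF(\beta)=\kappa\,\cE(\beta)+\alpha\frac{1-\beta}\beta.$$
It is finite by Lemma \ref{nu.lem}. Suppose that $\alpha>0$. Blowing up at Lebesgue points and taking a diagonal sequence, we obtain a line sequence with $\xi_\infty=\cF(\beta)\,dz$. Here $\beta<1$, again by Lemma \ref{nu.lem}. We fix this sequence and derive a contradiction.

Let $K$ be a large power of two, and let $\delta$ be small. We write $o(1)$ for quantities that tend to zero as $j\to\infty$. We write $\ee$ for quantities that tend to zero when $j\to\infty$, then $\delta\to0$, and then $K\to\infty$. Choose $\eta=\eta_j\to0$ so slowly that, on $B_{1/\eta}(p_j)$, we have $|\nabla u|\le1+\eta$ and $m_u$ has mass at most $\eta^3$. Let $\mathsf m$ be the restriction of $m_u$ to this ball.

\emph{Step 1: a tree of intervals.} Put
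$$\cZ(r)=\{y\in B_{100}(p_j):\theta(y,\delta r)\le\beta+\delta\}.$$
A dyadic interval $I\subset I_0=[0,1)$ is \emph{live} if its parent, if any, is live, and the following hold.
\begin{enumerate}
\item[(L1)] The concentric interval of length $|I|/\eta$ has $u_*\mathsf m$-measure at most $\eta|I|$.
\item[(L2)] Some $y_I\in\cZ(|I|)$ has $u(y_I)\in I$. We fix one such point.
\item[(L3)] $s_I:=(\fint_{B_{|I|}(y_I)}|\nabla u|^2)^{1/2}\ge1-\sqrt\delta$.
\end{enumerate}
An interval that is not live but has a live parent is \emph{stopped}. For large $j$, any fixed number of generations are live. Since $M_j$ is smooth, (L2) eventually fails, so the stopped intervals partition $I_0$. By the maximal inequality, those that violate (L1) have total length $O(\eta)$. For $t\in I_0$, let $y(t)=y_I$ for the smallest live $I$ containing $t$.

Rescale by $|I|$ about $y_I$, with $I$ live. By (L1) the geometry almost splits along $u$. Also $\theta(y_I,\cdot)$ lies between $\beta-o(1)$ and $\beta+\delta$ on $[\delta|I|,|I|/\delta]$. Hence:
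\begin{itemize}
\item[$(*)$] as $j\to\infty$ and then $\delta\to0$, any rescaled live intervals form a line sequence with parameters $(\beta,\kappa)$, and $y_I$ tends to the axis.
\end{itemize}
In this limit, points of $\cZ(|I|)$ at bounded distance from $y_I$ also tend to the axis. Induction from parent to child therefore shows that, if $y\in\cZ(|I|)$ and $|u(y)-u(y_I)|\le K^3|I|$, then
\begin{equation}\label{axis}
\text{$y$ is within $\ee|I|$ of the axis,}\qquad d(y,y_I)=|u(y)-u(y_I)|+\ee|I|.
\end{equation}
In particular, the boxes $Q_I=B_{10|I|}(y_I)\cap u^{-1}(I)$ are nested.

\emph{Step 2: the sharp entropy estimate.} For dyadic $r\le1$, let $M(r)$ be the $\mathsf m$-measure of the union of the balls $B_{10r}(y_I)$ over live $I$ of length $r$. We claim that
\begin{equation}\label{mass}
\log4\sum_rM(r)\le(4\pi+\ee)\delta.
\end{equation}
Call $I$ \emph{interior} if all dyadic intervals of length $|I|$ within distance $K^2|I|$ of it are live. A live $I$ that is not interior, or lies within $20|I|$ of such an interval of the same length, is within $2K^2|I|$ of an endpoint of a stopped interval at least as long. The lengths of all these $I$ sum to $O(K^2)$. By (L1), they contribute $o(1)$ to \eqref{mass}.

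Fix $r$. Let $\psi_I$ be a partition of unity on $\RR$ subordinate to the intervals $3I$ with $|I|=r$. Put $\varphi_I=\chi_I\psi_I(u)$, where $\chi_I$ is a cutoff between $B_{50r}(y_I)$ and $B_{60r}(y_I)$. Then $\sum\varphi_I\le1$, and by \eqref{axis} it suffices to bound the sum of $m_u(\varphi_I)$ over interior $I$.

Let $K^2r^2\le T\le4K^2r^2$, and let $t_I$ be the midpoint of an interior $I$. For $0\le z\le K^{3/2}r$, put $y_\pm=y(t_I\pm z)$. By $(*)$, \eqref{axis} and (F3), on the support of $\varphi_I$ we have
$$H_T(y_\pm,\cdot)\ge(1-\ee)\gamma(z),\qquad\gamma(z)=\beta^{-1}(4\pi T)^{-3/2}e^{-z^2/4T}.$$
Apply Lemma \ref{gap.lem} on $B=B_{100r}(y_I)$ to write $\ell=F_{y_-}-F_{y_+}=cu+w$. By (F3), $c=2z+O(r)$. With $\bar\cP=\cP(y_+,T)+\cP(y_-,T)$ and $\rho_I=\rho_u(B)$, the lemma gives
$$\Big(\fint_B|\nabla w|^3\Big)^{1/3}\le C(K)\,r\,(\bar\cP^{1/2}+\rho_I).$$
We estimate the cross term by \eqref{boch} and H\"older's inequality:
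\begin{align*}
m_\ell(\varphi_I)&\ge c^2m_u(\varphi_I)+2c\,m(u,w)(\varphi_I)\\
&\ge c^2m_u(\varphi_I)-C(K)r^3\rho_I(\bar\cP^{1/2}+\rho_I).
\end{align*}
The integrand in \eqref{ni} is a nonnegative quadratic expression. By the parallelogram inequality, its values for the poles $y_+$ and $y_-$ sum to at least $\frac12m_\ell$. Moreover,
$$\int_0^{K^{3/2}r}\gamma(z)c^2\,dz=\frac{1+\ee}{\pi\beta}.$$
Insert $\sum\varphi_I\le1$ in \eqref{ni}, and integrate over the $t$ that lie in live intervals of length $r$. Young's inequality absorbs the term containing $\bar\cP^{1/2}$, leaving
$$(1+\ee)\int\cP(y(t),T)\,dt\ge\frac1{4\pi\beta}\sum_Im_u(\varphi_I)-C(K)\sum_Ir\rho_I^2.$$
Now integrate against $dT/T$ and sum over $r$. For each $t$, \eqref{pinch} and (L2) bound the total integral of $\cP(y(t),\cdot)$ by $\log(1+\delta/\beta)+o(1)$. At most $Cs_0/r$ live intervals of length $r$ have centers in a given ball of radius $s_0\ge r$. So Lemma \ref{carl.lem} bounds the error terms by $C(K)\eta^3$. This proves \eqref{mass}.

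\emph{Step 3: the decomposition.} Let $\lambda$ be much smaller than $\delta$. Call a live $I$ \emph{steady} if some $y\in\cZ(|I|)$ with $u(y)\in I$ satisfies
$$\theta(y,\lambda|I|)-\theta(y,|I|/\lambda)\le\lambda.$$
By monotonicity of $\theta(y(t),\cdot)$, one of the last $N=N(\lambda)$ live intervals containing $t$ is steady. Define the \emph{cores} to be the maximal steady intervals having a stopped descendant within $N$ generations. They partition $I_0$. For live $I$ strictly containing a core, let $W_I$ be $Q_I$ minus the boxes of its two children. The sets $W_I$ and the boxes of the cores partition $Q_{I_0}$. On the piece belonging to $I$, put $s=s_I$. Then
\begin{equation}\label{split}
\xi\le\xi'+(1/s-1)_+\,\nu,\qquad\xi':=\Lambda_j^{-1}(1-|\nabla u|/s)_+\,\mu.
\end{equation}

We claim that
\begin{equation}\label{whit}
\textstyle\sum\xi'(W_I)\le\ee\,\delta.
\end{equation}
By $(*)$, points of $W_I$ lie at distance comparable to $|I|$ from the axis. We can thus cover $W_I$ by balls of radius $\epsilon^2|I|$ on which Proposition \ref{reg.prop} applies to $u/s_I$, where $\epsilon\to0$ as $\delta\to0$. We arrange that the eightfold dilates, for all $I$ together, have bounded overlap. Let $\mathcal U$ be their union. By \eqref{reg2}, it suffices to show that $\nu(\mathcal U)\lesssim\delta$.

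As $\lambda\to0$, rescaled cores $J$, with the functions $u/s_J$, form line sequences with cone parameter in $[\beta,\beta+\delta]$. For $\lambda$ small, Lemma \ref{nu.lem} therefore gives
$$\nu(Q_J)\ge\big(4\pi\kappa(1-\beta)-C\delta\big)|J|.$$
Since $\nu(Q_{I_0})\to4\pi\kappa(1-\beta)$, we get $\sum\nu(W_I)\lesssim\delta$. Next consider a point of $\mathcal U\cap Q_J$ arising from $W_I$. If $|I|<\delta|J|$, its $u$-value is within $2\delta|J|$ of an endpoint of $J$. Otherwise, it is the center of an almost Euclidean ball of radius $\epsilon\delta|J|$, and so stays away from the axis. For $\lambda$ small, Lemma \ref{nu.lem} gives $\nu(\mathcal U\cap Q_J)\lesssim\delta|J|$. The same reasoning bounds $\nu(\mathcal U\setminus Q_{I_0})$, and \eqref{whit} follows.

\emph{Step 4: the average loss in the gradient.} We claim that
\begin{equation}\label{loss}
\int_{Q_{I_0}}(1/s-1)_+\,d\nu\le\big(4\pi\kappa(1-\beta)+\ee\big)\frac\delta\beta,\qquad\sum_{\text{cores}}|J|(1/s_J-1)_+\le(1+\ee)\frac\delta\beta.
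\end{equation}
Let $\omega$ be $\nu$ restricted to $Q_{I_0}$, or else $\sum|J|\delta_{y_J}$. Let $\bar\omega$ be $4\pi\kappa(1-\beta)$ or $1$ accordingly. By \eqref{heat}, (L1) and (L3), on the piece belonging to $I$ we have
$$(1/s-1)_+\le(1+\ee)\sum_{|I|\le r\le1}\int_{K^2r^2}^{4K^2r^2}\sP_T\mathsf m\,dT+o(1).$$
Let $\omega_r$ be the part of $\omega$ on pieces with $|I|\le r$. By symmetry of the heat kernel, we must estimate $\int\sP_T\omega_r\,d\mathsf m$ for $T$ in the displayed range.

Within distance $K^2r$ of a live center $y_I$ with $|I|=r$, we have
$$\sP_T\omega_r\le\frac{\bar\omega+\ee}{4\pi\beta T}.$$
This follows from $(*)$, Lemma \ref{nu.lem}, \eqref{axis} and the formula in (F3), together with the linear growth of $\omega_r$. At distance more than $2^lK^2r$ from all such centers, $\sP_T\omega_r\lesssim T^{-1}\exp(-4^lK^2/C)$. The set of points within distance $2^lK^2r$ of these centers has $\mathsf m$-measure at most $M(2^lK^2r)$, where $M$ is read as $\eta^3$ at radii above $1$. Sum over $l$ and $r$. The shift of scales costs $o(1)$, and \eqref{mass} gives \eqref{loss}.

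\emph{Step 5: the cores.} By (L1), any sequence of rescaled cores $J$ subconverges, as $j\to\infty$, to a product $\RR\times Y$, with $u/s_J\to z$. Its asymptotic volume ratio is at least $\beta$. By Lemma \ref{conc.lem}, the limit of $\xi'$ is carried by the singular lines. By blowing up, its density on a line with parameter $\beta_i$ is at most $\cF(\beta_i)$. By (F2), $\sum(1-\beta_i)\le1-\beta$. Since $\cF$ is convex and decreasing with $\cF(1)=0$, it follows that
\begin{equation}\label{core1}
\xi'(Q_J)\le\big(\cF(\beta)+o(1)\big)|J|/s_J.
\end{equation}
Now consider why the chosen descendant of $J$ was stopped. If (L2) failed, then every line meeting the box has $\beta_i\ge\beta+\delta$. Convexity then improves \eqref{core1} to
$$\xi'(Q_J)\le\big(\cF(\beta+\delta)+\cF(1-\delta)+o(1)\big)|J|/s_J.$$
The cores for which (L1) failed have total length $o(1)$. If only (L3) failed, then $s_J\le1-\sqrt\delta+o(1)$, so by \eqref{loss} such cores have total length $O(\sqrt\delta)$. The two bounds for $\xi'(Q_J)$ differ by $O(\delta)|J|$.

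Since $\xi(Q_{I_0})\to\cF(\beta)$, combining these facts with \eqref{split}, \eqref{whit} and \eqref{loss} yields
$$\cF(\beta)\le\Big(1+\frac\delta\beta\Big)\big(\cF(\beta+\delta)+\cF(1-\delta)\big)+4\pi\kappa(1-\beta)\frac\delta\beta+\ee\,\delta.$$
Dividing by $\delta$ and passing to the limit, we find
$$0\le\cF'(\beta)+\frac{\cF(\beta)+4\pi\kappa(1-\beta)}\beta-\cF'(1)=-\frac\alpha\beta+\alpha.$$
This is impossible, as $\alpha>0$ and $\beta<1$.
\end{proof}

\section{Scalar curvature and the asymptotic volume ratio}\label{main.sec}

We first use the case $\kappa=0$ to remove the normalization.

\begin{lemma}\label{finite.lem}
Every ball in every manifold satisfies $\mu(B_r)\le C(V_0)\,r$.
\end{lemma}

\begin{proof}
Suppose not. Nearly maximize $\mu(B_r(x))/r$ among balls whose fourfold dilate lies in a given large ball, and rescale. This produces $(M_j,x_j)$ and $\Lambda_j\to\infty$ with $\mu(B_1(x_j))\ge\Lambda_j/2$, such that \eqref{growth} holds for balls of radius at most $1/2$ centered in $B_2(x_j)$. Let $\mu_\infty\ne0$ be a limit of $\mu/\Lambda_j$ on $B_2$.

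By \eqref{reg1}, $\mu_\infty$ vanishes on $\{\theta>1-\epsilon\}$ for some $\epsilon>0$. By (F4) and \eqref{growth}, there is a point where $\mu_\infty$ has positive upper one-dimensional density and every tangent cone splits a line. Blowing up there gives a line sequence with $\kappa=0$ and $\nu_\infty+\xi_\infty\ne0$. This contradicts Lemma \ref{nu.lem} and Proposition \ref{line.prop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{line.thm}]
By Lemma \ref{finite.lem}, we may take $\Lambda_j$ to be constant. Now combine Lemma \ref{nu.lem} and Proposition \ref{line.prop} with the identity $4\pi(1-\beta)+\cE(\beta)=2\pi(\beta^{-1}-\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
Given $r_j\to\infty$, pass to a subsequence along which $(M,r_j^{-2}g)$ converges to a cone, whose volume ratio is $V$. We must estimate $\mu(B_1)$ in the rescaled metrics. By Lemma \ref{finite.lem}, small neighborhoods of the vertex are negligible. With $b$ as in Lemma \ref{cone.lem}, write
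$$\mu=|\nabla b|\,\mu+(1-|\nabla b|)\,\mu.$$
By that lemma and the coarea formula, the first term contributes $8\pi(1-V)$ in the limit. Subharmonicity of $|\nabla G|^2$ gives $|\nabla b|\le1+o(1)$ on annuli, so the limit of the second term is nonnegative. This proves the lower bound.

By Lemma \ref{conc.lem} applied to $G$, the limit of the second term is carried by the singular rays of the cone. Blow up at a point of a ray with parameter $\beta_i$, taking for $u$ an affine function of $G$. Proposition \ref{line.prop} shows that the density there is at most $\cE(\beta_i)$. By (F2) and convexity, $\sum\cE(\beta_i)\le2\cE(V)$. Finally,
$$8\pi(1-V)+2\cE(V)=4\pi\Big(\frac1V-V\Big).\qedhere$$
\end{proof}

\section{Examples approaching the upper bound}\label{ex.sec}

The examples are built from warped products over nearly singular spheres, whose cross-sections vary slowly as in \cite{CN}. A conformal change then lengthens the two axes.

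\begin{proof}[Proof of Theorem \ref{sharp.thm}]
Fix $V<l<\beta<1$ and $\frac13<k<\frac12$. On $S^2$, consider metrics
$$\gamma=\Theta(x)^{-1}dx^2+\Theta(x)\,d\vartheta^2,\qquad0\le x\le2l,$$
with $\Theta$ symmetric about $l$ and $\Theta(0)=0$. Put $w=\Theta'/2$. The metric is smooth if $w(0)=1$. Its area form is $dx\,d\vartheta$, and its curvature is $K_\gamma=-w'$.

\emph{Step 1: the cross-section.} Let $x_1\le l/8$, and let $\zeta$ be a nonincreasing cutoff, equal to $1$ on $[0,x_1]$ and to $0$ beyond $2x_1$. For small $c>0$, define on $[0,l]$
$$Z=1+c\,\zeta\log\frac1{x+x_0},\qquad\bar w=\beta Z^k,\qquad w=\bar w-\frac{\beta x}l,\qquad U=\frac13\log Z,$$
where $x_0>0$ is determined by $\bar w(0)=1$. Then $K_\gamma=\beta/l+\bar K$, with $\bar K=-\bar w'\ge0$. Extend $U$ symmetrically. On $[x_1,l]$ it is $O(c)$ in $C^2$.

On $[0,x_1]$, put $y=x+x_0$. Then $\bar K=kc\bar w/(Zy)$, $U'=-c/(3Zy)$ and $w\ge\frac78\bar w$. Hence
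\begin{equation}\label{ex1}
|\nabla U|^2\le Cc\bar K,\qquad-\frac{\bar K}{3k}\le wU'\le0,
\end{equation}
and $wU'$ is the Hessian of $U$ in the unit angular direction. A direct calculation gives
$$-\Delta U-|\nabla U|^2=\frac c{3Zy^2}\Big(2wy-\Theta+\frac{2c\Theta}{3Z}\Big).$$
Here $0\le\Theta-2wx=2\int_0^xtK_\gamma\,dt\le\beta x^2/l+2kcx\bar w/Z$, because $\bar w/Z$ increases with $x$. Since $\frac43\cdot\frac78>2k$, we obtain
\begin{equation}\label{ex2}
-\Delta U-|\nabla U|^2\ge\frac{c^2}{Cy}-Cc.
\end{equation}

\emph{Step 2: the conformal change.} Let $g=dr^2+f(r)^2\gamma$ on a compact range of $r$. Assume that $f$ is comparable to $r$, that $0<f'\le1$, and that $-ff''\ge m$ for a constant $0<m<\beta/l-1$. Then $f^2\Ric$ is at least $m$ in the radial direction and at least $m+\bar K$ tangentially. Let $\chi(r)$ be a cutoff supported in this range, with $r|\chi'|+r^2|\chi''|\le C\sqrt\chi$. For $\tilde U=\chi U$, the metric $\tilde g=e^{2\tilde U}g$ has
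$$\widetilde\Ric=\Ric-\nabla^2\tilde U+d\tilde U^2-(\Delta\tilde U+|\nabla\tilde U|^2)g.$$
For $x\ge x_1$ this is positive when $c$ is small. For $x\le x_1$, use the orthonormal frame along $r,x,\vartheta$. By \eqref{ex1} and \eqref{ex2},
$$f^2\widetilde\Ric\ge\operatorname{diag}\Big(m,\ m+\big(1-\tfrac1{3k}\big)\bar K,\ m\Big)+\Big(\frac{\chi c^2}{Cy}-C\sqrt\chi\,U-Cc\Big)I+E,$$
where $E$ has only $rx$ entries, of size $O(|\nabla U|)$. Since $U\le c\log(1/y)$ and $C\sqrt\chi\,U\le m/4+C'\chi U^2/m$, the middle coefficient is at least $-m/2$ for small $c$. By \eqref{ex1}, the diagonal then dominates $E$. Thus $\widetilde\Ric\ge0$ once $c$ is small in terms of $m$ and $x_1$.

Where $\chi=1$, we have $\tilde R\,d\widetilde{\vol}=e^U(R-4\Delta U-2|\nabla U|^2)\,d\!\vol$. Integrating by parts over $S^2$, we see that the total scalar curvature per unit of $r$ is at least
\begin{equation}\label{ex3}
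\int_{S^2}2e^U\bar K=8\pi\int_\beta^1\Big(\frac{\bar w}\beta\Big)^{1/3k}d\bar w.
\end{equation}

\emph{Step 3: assembling the metric.} Start with the round $\gamma$ of area $4\pi l$. Take $f=r/\sqrt l$ near zero, and bend $f$ concavely until $f'<1$, keeping $f'>\sqrt{V/l}$. At stage $i$, perform Step 2 with $\chi=1$ on a range $[r_i,ir_i]$. We let $x_1\to0$ as $i\to\infty$, and take $r_i$ so large that earlier stages occupy a fraction of $[0,r_i]$ tending to zero. By choosing first $m$ and then $c$, we make the loss in $f'$ during this stage as small as we like.

Between stages, interpolate the functions $\Theta$ linearly, at speed $\sigma$ in $\log r$. This preserves the area form and the bound $K_\gamma\ge\beta/l$. As the area form is fixed, the radial entry of $f^2\Ric$ is $-2ff''-O(\sigma^2)$. The mixed entries are $O(\sigma)$, and the tangential block is at least $\beta/l-1-O(\sigma)$. Taking $-ff''=C\sigma^2$ makes $\Ric\ge0$. The interpolation takes time $O(1/\sigma)$, so the loss in $f'$ is $O(\sigma)$. All losses can therefore be made summable. With additional bending where $\gamma$ is constant, we arrange that $f'\to\sqrt{V/l}$.

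The result is a complete metric on $\RR^3$ with $\Ric\ge0$. Its distance from the origin is $(1+o(1))r$, since a path can run radially in $\{2x_1\le x\le2l-2x_1\}$ and then move a distance $O(r\sqrt{x_1})$ sideways. The conformal factors are bounded and are supported on a fraction $O(x_1)$ of the area, so the asymptotic volume ratio is $l\lim f'^2=V$. Along the radii $ir_i$, the upper limit of $r^{-1}\int_{B_r}\tilde R$ is at least \eqref{ex3}. As $\beta\downarrow V$ and $k\downarrow\frac13$, this tends to $4\pi(V^{-1}-V)$.
\end{proof}

\end{document}
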